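\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}

\title{\textbf{Average metrics, distal automorphisms, and Kakutani
equivalence of direct products}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The direct product of two standard (zero entropy loosely Bernoulli)
automorphisms need not be standard, but an ergodic product is standard when
one factor is distal. We prove the converse: {\it an ergodic automorphism has
a standard product with every weakly mixing automorphism of rank one if and
only if it is distal}. More generally, {\it if $T$ and $T'$ are ergodic
automorphisms of zero entropy, then $T\times S$ and $T'\times S$ are Kakutani
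equivalent for all such $S$ if and only if $T$ and $T'$ are isomorphic or both
are distal}. The proof rests on a relative form of Vershik's criterion for
discrete spectrum in terms of average metrics.
\end{abstract}

\tableofcontents

\section{Introduction}

Passing to an induced automorphism can destroy the spectrum, the mixing
properties and the factors of a system. For this reason Kakutani equivalence,
the relation generated by inducing, is much coarser than isomorphism. Its
simplest class consists of the {\it standard} automorphisms, those equivalent
to an irrational rotation. It was described by Feldman \cite{F} and Katok
\cite{K}, and it contains all aperiodic ergodic systems of finite rank.

This class is not closed under direct products. Ornstein, Rudolph and Weiss
\cite{ORW} constructed a rank one automorphism whose square is not standard,
and Ratner \cite{R1} proved the same for the square of the horocycle flow.
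Later examples include products of Kochergin flows (Kanigowski and Wei
\cite{KW}) and of certain staircase transformations (Kanigowski and de la Rue
\cite{KR}). On the other hand, there are weakly mixing and even mixing
automorphisms with standard square \cite{G,GK}; see also Swanson's
construction of loosely Bernoulli products \cite{Sw}. In all these results
the two factors are special or are adapted to each other.

One positive result needs no adaptation. Standardness passes to isometric
extensions and inverse limits \cite{ORW}, so a {\it distal} automorphism can
be multiplied by any standard one, as long as the product is ergodic. This
leaves the {\it multiplier problem}: which automorphisms have this property?
We cannot point to a first printed statement of the question. As far as we
know, it has remained undecided even whether some nontrivial weakly mixing
automorphism has the property.

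We show that {\it the multipliers are exactly the distal automorphisms}. In
fact much more is true. {\it An ergodic automorphism of zero entropy that is
not distal is determined up to isomorphism, among the ergodic automorphisms of
zero entropy, by the Kakutani classes of its products with weakly mixing
automorphisms of rank one.} Thus Kakutani equivalence of all these products
merges the distal systems into one class and identifies nothing else.

The idea comes from Vershik's paper \cite{V}. One averages a metric along the
orbits and looks at the size of the balls of the average metric. Their
$\varepsilon$-entropy stays bounded precisely when the spectrum is discrete
(see also \cite{Fe,VPZ}, and \cite{L} for a relative version). No rate of
growth is required, and this suits our problem, because nothing quantitative
is known about $T$. We use a form of this principle over the maximal distal
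factor: the balls of average metrics become negligible both on the fibres and
on pieces of orbits of a fixed large length. We then construct $S$ with
Ornstein's random spacers \cite{O}, as in \cite{ORW}, at the scales where this
has already happened. The spacers move the $T$-coordinate out of any
prescribed ball, unless the two blocks of $S$ being compared occupy the same
position. Hence a change of time has essentially no freedom left.

Section~2 recalls the necessary notions. The estimate for average metrics is
proved in Section~3, and $S$ is constructed in Section~4. In Section~5 we
study matchings of orbits and show that a Kakutani equivalence of the products
can be straightened to an isomorphism. The main theorems are in Section~6. The
last section compares them with earlier work and states what remains open.

\section{Average metrics and Kakutani equivalence}

Automorphisms act on Lebesgue probability spaces, and null sets are discarded
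without comment. Let $V$ be an automorphism and $\zeta$ a finite partition.
The {\it cut semimetric} $\rho_\zeta$ equals $0$ on pairs of points from one
atom and $1$ on other pairs. Its average is
$$\frac1N\sum_{n=0}^{N-1}\rho_\zeta(V^nz,V^nz').$$
The $\varepsilon$-entropy of a semimetric is the logarithm of the least number
of open $\varepsilon$-balls that cover a set of measure greater than
$1-\varepsilon$.

In Kakutani equivalence the two orbits may be read at different times. A
{\it matching} is a set $M\subset\mathbb Z^2$ such that $(n-m)(n'-m')>0$ for
any distinct $(n,n'),(m,m')\in M$. Feldman's semimetric is
$$\bar f_N(z,z')=1-\frac1N\max|M|,$$
where the maximum is over the matchings $M\subset[0,N)^2$ with
$\rho_\zeta(V^nz,V^{n'}z')=0$ for all $(n,n')\in M$. For words of arbitrary
lengths, let $d$ be the least number of insertions and deletions turning one
into the other. This is a metric, subadditive under concatenation. The
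$d$-distance between the $\zeta$-names of length $N$ of $z$ and $z'$ is
$2N\bar f_N(z,z')$.

Two aperiodic ergodic automorphisms are {\it Kakutani equivalent} if they have
isomorphic induced automorphisms. An ergodic automorphism is {\it distal} if
it is obtained from the trivial one by a countable transfinite sequence of
isometric extensions and inverse limits. We use the following classical facts.

\medskip\noindent
(F1) \cite{K,ORW} Kakutani equivalence is an equivalence relation. All
odometers and irrational rotations lie in one class, the standard class, whose
members have zero entropy. An ergodic isometric extension of a standard
automorphism is standard, and so is the inverse limit of a sequence of
standard automorphisms.

\medskip\noindent
(F2) (Furstenberg \cite{Fu}, Zimmer \cite{Z}; see \cite[Ch.~9, 10]{Gl}.) Every
ergodic automorphism has a largest distal factor, and its relatively
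independent square over this factor is ergodic.

\medskip
The known half of the multiplier problem follows at once.

\begin{proposition}\label{distal}
Every ergodic joining of a distal automorphism with a standard automorphism
$S$ is standard.
\end{proposition}

\begin{proof}
Inside the joining, join each factor of the distal tower with $S$. An
extension is isometric when its $L^2$-space is spanned by invariant modules of
finite rank over the base, and this property survives the operation. We obtain
a tower of isometric extensions and inverse limits that starts at $S$. Apply
(F1) and transfinite induction.
\end{proof}

\section{Average metrics over the distal factor}

In Sections 3--5 we fix ergodic automorphisms $T$ of $X$ and $T'$ of $X'$,
both of zero entropy, and assume that {\it $T$ is not distal}. The space $X'$
may be finite. It is convenient to put $X^*=X\sqcup X'$, to write $T$ for the
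automorphism of $X^*$ acting as $T$ on $X$ and as $T'$ on $X'$, and to write
$\mu$ for the sum of the two measures. Partitions of $X^*$ always refine
$\{X,X'\}$.

Let $\DD$ be the $\sigma$-algebra of the largest distal factor of $X$, and let
$\mu_x$ be the conditional measure on the fibre through $x\in X$. Let
$\lambda_x^R$ be the uniform measure on the points $T^\omega x$,
$0\le\omega<R$.

Take a finite partition $\PP$ of $X^*$ and integers $t=(t_0,\dots,t_{q-1})$.
Equip $\mathbb R^q$ with the inner product
$\langle v,w\rangle=q^{-1}\sum v_iw_i$. For atoms $C\subset X$ and
$C'\subset X^*$ of $\PP$, set $g_C(x)=1_C(x)-\mu_x(C)$ and
$$v_C(x)=\bigl(g_C(T^{t_i}x)\bigr)_{i<q},\qquad
\varphi_{C'}(x')=\bigl(1_{C'}(T^{t_i}x')\bigr)_{i<q}.$$
These vectors lie in the unit ball.

\begin{definition}
The discrepancy of a pair $(x,x')\in X\times X^*$ is
$$D_t(x,x')=\sum_{C,C'}|\langle v_C(x),\varphi_{C'}(x')\rangle|.$$
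\end{definition}

If $f:X\times X^*\to[0,1]$ is constant on the rectangles $C\times C'$, then
\begin{equation}\label{disc}
\Bigl|\frac1q\sum_if(T^{t_i}x,T^{t_i}x')-
\frac1q\sum_i\int f(u,T^{t_i}x')\,d\mu_{T^{t_i}x}(u)\Bigr|\le D_t(x,x').
\end{equation}
For $f=\rho_\PP$, the first sum is the average metric along the times $t_i$,
and the second is its mean value over the fibres. So the set
$\{x:D_t(x,x')\ge\eta\}$ contains every point that is closer to $x'$ than this
mean value by at least $\eta$. It plays the role of a ball of the average
metric, and we shall show that it is small.

\begin{lemma}\label{bessel}
Let $v$ be a measurable map from $X$ to the unit ball of a Euclidean space,
let $\lambda$ be a probability measure on $X$, and put
$I(\lambda)=\iint|\langle v(x),v(u)\rangle|\,d\lambda(x)\,d\lambda(u)$. Then
$\int|\langle v,\varphi\rangle|\,d\lambda\le I(\lambda)^{1/2}$ whenever
$\|\varphi\|\le1$.
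\end{lemma}

\begin{proof}
If $\sigma$ is the sign of $\langle v,\varphi\rangle$, the integral equals
$\langle\int\sigma v\,d\lambda,\varphi\rangle$, and
$\|\int\sigma v\,d\lambda\|^2\le I(\lambda)$.
\end{proof}

\begin{proposition}\label{thin}
Let $\PP$, an integer $H\ge1$, and $\eta,\kappa>0$ be given. Every
sufficiently large $R$ has the following property. For all sufficiently large
$q$ and all $t$ with $iH\le t_i<(i+1)H$, the sets
$B(x')=\{x\in X:D_t(x,x')\ge\eta\}$ satisfy
$$\int_X\max_{x'}\mu_x(B(x'))\,d\mu(x)\le\kappa,\qquad
\int_X\max_{x'}\lambda^R_x(B(x'))\,d\mu(x)\le\kappa .$$
\end{proposition}

Only finitely many different sets $B(x')$ occur, so the maxima are measurable.

\begin{proof}
Let $I_C$ be the functional of Lemma~\ref{bessel} for $v_C$. For any
probability measure $\lambda$ on $X$, that lemma and Markov's inequality give
$$\max_{x'}\lambda(B(x'))\le\eta^{-1}|\PP|\sum_CI_C(\lambda)^{1/2}.$$
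It therefore suffices to make $\int I_C(\mu_x)\,d\mu$ and
$\int I_C(\lambda_x^R)\,d\mu$ small for each $C$.

For a bounded real function $u$ on $X$ with $E(u|\DD)=0$, consider the even
sequence
$$c_u(n)=\|E(u\cdot u\circ T^n\,|\,\DD)\|_2 .$$
Its square is the correlation sequence of $u\otimes u$ in the relative square,
where $u\otimes u$ has integral zero. By (F2), the Ces\`aro means of $c_u^2$,
and hence those of $c_u$, tend to zero. The $t_i$ are distinct points of
$[0,qH)$. Hence, uniformly in $t$,
\begin{equation}\label{ces}
\frac1{q^2}\sum_{i,j}c_u(t_i-t_j)\le\frac2q\sum_{0\le n<qH}c_u(n)
\longrightarrow0\qquad(q\to\infty).
\end{equation}

Put $g=g_C$. By the Cauchy--Schwarz inequality,
$$\Bigl(\int I_C(\mu_x)\,d\mu\Bigr)^2\le\frac1{q^2}\sum_{i,j}c_g(t_i-t_j)^2,$$
which tends to zero by \eqref{ces}, since $c_g\le1$.

Next, with $n=\omega'-\omega$, we have
$$\langle v_C(T^\omega x),v_C(T^{\omega'}x)\rangle
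=\frac1q\sum_i(g\cdot g\circ T^n)(T^{t_i+\omega}x).$$
Write $g\cdot g\circ T^n=e_n+u_n$, where $e_n$ is the conditional expectation
with respect to $\DD$. The contribution of $e_n$ has $L^2$-norm at most
$c_g(n)$. The squared norm of the contribution of $u_n$ is at most the left
side of \eqref{ces} for $u=u_n$. Therefore
$$\limsup_{q\to\infty}\ \sup_t\int I_C(\lambda_x^R)\,d\mu\le
\frac1{R^2}\sum_{0\le\omega,\omega'<R}c_g(\omega'-\omega),$$
and the right side tends to zero as $R\to\infty$.
\end{proof}

The order of the quantifiers matters: $R$ is chosen before $q$. Thus shifts
that are arbitrarily short compared with the averaging interval already take
a point out of any given ball.

\section{Construction of the second factor}

\subsection{Towers over an odometer}

The parameters will be integers $q_k\ge2$, $R_k\ge1$ and
$\omega_{k,i}\in[0,R_k)$, where $k\ge0$, $0\le i<q_k$ and $\omega_{k,0}=0$.
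Put $Q_0=h_0=1$ and
$$Q_{k+1}=q_kQ_k,\quad H_k=h_k+R_k,\quad h_{k+1}=q_kH_k,\quad
t_k(i)=iH_k+\omega_{k,i}.$$
Let $\OO=\varprojlim\mathbb Z/Q_k\mathbb Z$, with Haar measure. Its elements
are written as $a=\sum a_kQ_k$ with digits $0\le a_k<q_k$. For an integer
$n=\sum n_kQ_k\ge0$, put
$$\tau(n)=\sum_kt_k(n_k).$$
By induction $\tau(Q_k-1)<h_k$. Since $t_k(i+1)-t_k(i)>h_k$, the function
$\tau$ is strictly increasing.

For $a\in\OO\setminus\{-1\}$, put $r(a)=\tau(n+1)-\tau(n)$, where
$n=a\bmod Q_k$ and $k$ is such that $n\ne Q_k-1$. This does not depend on $k$.
We will have $\sum R_k/h_k<\infty$, so that
$$\int r\,da\le\sup_k\frac{h_k}{Q_k}=\prod_k\Bigl(1+\frac{R_k}{h_k}\Bigr)<\infty .$$
Let $S$ be the integral automorphism over $a\mapsto a+1$ with height function
$r$. It is ergodic and standard. It has rank one: its $k$th tower has base
$\{a\equiv0\bmod Q_k\}$ and height $\tau(Q_k-1)+1$.

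Put $Z=X\times\OO$, $Z'=X'\times\OO$ and $Z^*=Z\sqcup Z'$, and let $\nu$ be
the product of $\mu$ and the Haar measure. The automorphisms $T\times S$ and
$T'\times S$ induce on $Z$ and $Z'$ the skew product
$$V(x,a)=(T^{r(a)}x,\ a+1).$$

Every orbit of $V$ splits into {\it $k$-blocks}, that is, segments of length
$Q_k$ that begin at a point with $a\equiv0\bmod Q_k$. The {\it position} of
$z=(x,a)$ in its $k$-block is $a\bmod Q_k$. The first coordinate of the
initial point of this block is
$$z^{(k)}=T^{-\tau(a\bmod Q_k)}x .$$
On each of $Z$ and $Z'$, the variable $z^{(k)}$ has the same distribution as
$x$ and is independent of $a$. Moreover,
\begin{equation}\label{base}
z^{(0)}=x,\qquad z^{(k)}=T^{t_k(a_k)}z^{(k+1)}.
\end{equation}

\subsection{The choice of parameters}

Put $\eta_k=10^{-4}2^{-k}$ and $p_k=16^{-1/\eta_k}$. Fix an increasing
sequence of finite partitions $\xi_k$ of $X^*$ that separates points.

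Together with the parameters we construct sets $G_k\subset X$ and families of
sets $B_k(x')\subset X$, $x'\in X^*$. For each $k$, the map
$x'\mapsto B_k(x')$ is measurable and takes finitely many values. If
$x\in B_k(x')$, we say that $x$ is {\it close to $x'$ at level $k$}. We
require the following properties.
\begin{itemize}
\item[(A)] The function $m_k(x)=\max_{x'}\mu_x(B_k(x'))$ satisfies
$\int_X m_k\,d\mu\le\eta_k^2$.
\item[(B)] $\mu(G_k)\ge1-\eta_k$, and $\lambda_x^{R_k}(B_k(x'))\le p_k$ for
all $x\in G_k$ and $x'\in X^*$.
\item[(C)] $k<R_k\le\eta_kh_k$ for $k\ge1$.
\end{itemize}

\medskip\noindent\textbf{Level zero.}
The diagonal is an invariant subset of the relative square of $X$. It does not
have full measure, since $T$ is not distal, so by (F2) it is null.
Consequently $\int\sum_{C\in\xi_j}\mu_x(C)^2\,d\mu\to0$, and there is a finite
partition $\zeta$ of $X$ with
$$\int_X\max_{C\in\zeta}\mu_x(C)\,d\mu\le\min(\eta_0^2,\ p_0/2).$$
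Let $B_0(x')$ be the atom of $\zeta$ containing $x'$ if $x'\in X$, and the
empty set otherwise. Then (A) holds. All atoms have measure at most $p_0/2$,
so the ergodic theorem provides $R_0$ and $G_0$ satisfying (B).

\medskip\noindent\textbf{The inductive step.}
Suppose that $h_k$, $R_k$, $B_k$ and $G_k$ have been chosen. Take a finite
partition $\PP_k$ of $X^*$ such that
\begin{itemize}
\item $\PP_k$ refines $T^{-n}\xi_k$ for $0\le n<h_k$;
\item every set $B_k(x')$ is a union of atoms of $\PP_k$, and $B_k(x')$
depends only on the atom containing $x'$.
\end{itemize}
Given a map $\psi:\PP_k\to\PP_k$, we say that $x$ is {\it $\psi$-close} to
$x'$ at level $k$ if $x$ is close to the points of $\psi(C')$, where $C'$ is
the atom containing $x'$. Ordinary closeness corresponds to
$\psi=\mathrm{id}$. In the rest of this step we often write $q,H,t_i,\omega_i$
for $q_k,H_k,t_k(i),\omega_{k,i}$.

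Apply Proposition~\ref{thin} to $\PP_k$, $H$, $\eta_k$ and
$\kappa=\min(\eta_{k+1}^2,\eta_{k+1}p_{k+1})$, and choose $R_{k+1}>k+1$
accordingly. Once $q$ and the $\omega_i$ are chosen, we put
\begin{equation}\label{next}
B_{k+1}(x')=\{x\in X:D_t(x,x')\ge\eta_k\}.
\end{equation}
If $q$ is large, then (A), (B) and (C) hold at level $k+1$, whatever the
$\omega_i$ are. Here $G_{k+1}$ is obtained from Markov's inequality. We also
take $q\ge1/\eta_k$.

Since the entropy is zero, the Shannon--McMillan theorem gives, for large $q$,
a set $Y_k\subset X^*$ with $\mu(X^*\setminus Y_k)\le\eta_k$ which is a union
of at most $\exp(\eta_k^2q/8)\le2^q$ atoms of
$\bigvee_{0\le n<qH}T^{-n}\PP_k$. This set does not depend on the $\omega_i$.

Given $x\in X$, $x'\in X^*$ and $\psi$, call a cell $(i,i')\in[0,q)^2$
{\it marked} if
$$i\ne0,\quad i\ne i',\quad T^{iH}x\in G_k,\quad
T^{t_i}x\text{ is $\psi$-close to }T^{t_{i'}}x'\text{ at level }k.$$
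The next lemma completes the step.

\begin{lemma}\label{random}
For all large $q$, the numbers $\omega_i$ can be chosen with the following
properties.
\begin{itemize}
\item[\rm(a)] There is a set $W_k\subset X$ with $\mu(W_k)\le\eta_k$ such
that, for $x\in X\setminus W_k$, $x'\in Y_k$ and every $\psi$, any matching
consisting of marked cells has at most $2\eta_kq$ elements.
\item[\rm(b)] If $x,x'\in Y_k$ and $f$ is the indicator of a rectangle whose
sides are unions of atoms of $\PP_k$, then
$$\Bigl|\frac1q\sum_i\bigl(f(T^{t_i+1}x,T^{t_i+1}x')-
f(T^{t_i}x,T^{t_i}x')\bigr)\Bigr|\le\frac1{R_k}+2\eta_k .$$
\item[\rm(c)] The empirical distribution of the pairs
$(\omega_i,\omega_{i+1})$, $0\le i<q-1$, is within $\ell^1$-distance $\eta_k$
of the uniform distribution on $[0,R_k)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_{q-1}$ be independent and uniform in $[0,R_k)$. We
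show that each property holds with probability tending to $1$. For (c) this is
the law of large numbers.

(a) Put $m=\lceil\eta_kq\rceil$. Fix $x,x',\psi$ and a matching
$(i_1,i_1'),\dots,(i_m,i_m')$, listed in increasing order.

Suppose first that $i_s>i_s'$ for all $s$. The variables $\omega_j$ with
$j<i_s$ determine both the point $T^{t_{i_s'}}x'$ and whether the first $s-1$
cells are marked. Conditionally on these variables, the cell $(i_s,i'_s)$ is
marked with probability at most $p_k$, by (B). So all $m$ cells are marked
with probability at most $p_k^m\le16^{-q}$. If $i_s<i_s'$ for all $s$, the
same bound follows by taking the cells in decreasing order and conditioning on
the $\omega_j$ with $j>i_s$.

There are at most $4^q$ matchings and $|\PP_k|^{|\PP_k|}$ maps $\psi$. The
point $x'\in Y_k$ matters only through one of at most $2^q$ atoms. Let $W_k$
be the set of $x$ for which some $x'\in Y_k$ and some $\psi$ give a matching
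of $m$ marked cells on one side of the diagonal. By Fubini's theorem, the
expectation of $\mu(W_k)$ is at most $2|\PP_k|^{|\PP_k|}2^{-q}$, which tends
to zero. A matching with more than $2\eta_kq$ marked cells has at least $m$ of
them on one side. This proves (a).

(b) The summands are independent and bounded by $1$ in absolute value. For
$i\ge1$ their expectations are at most $1/R_k$ in absolute value, by
telescoping, and the term $i=0$ contributes at most $1/q\le\eta_k$. By
Hoeffding's inequality, the required estimate fails with probability at most
$2\exp(-\eta_k^2q/2)$. As $t_i+1<qH$, there are at most $\exp(\eta_k^2q/4)$
pairs of atoms to consider, and the number of functions $f$ does not depend on
$q$.
\end{proof}

\begin{lemma}\label{wm}
The automorphism $S$ is weakly mixing. In particular, $V$ is ergodic on $Z$
and on $Z'$.
\end{lemma}

\begin{proof}
An eigenfunction with eigenvalue $\theta$ gives a function $F$ on $\OO$ with
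$|F|=1$ and $F(a+1)=\theta^{r(a)}F(a)$. If $a_k=i<q_k-1$, then
$$F(a+Q_k)=\theta^{H_k+\omega_{k,i+1}-\omega_{k,i}}F(a).$$
By Lemma~\ref{random}(c),
$$\Bigl|\int F(a+Q_k)\overline{F(a)}\,da\Bigr|\le
\Bigl|\frac1{R_k}\sum_{0\le\omega<R_k}\theta^\omega\Bigr|^2+O(\eta_k).$$
The left side tends to $1$, because $Q_k\to0$ in $\OO$. Since
$R_k\to\infty$, it follows that $\theta=1$.
\end{proof}

\section{Matchings of orbits}

\subsection{Defective pairs}

We first collect the points at which some estimate of Section~4 may fail. Let
$E_k$ be the set of $z=(x,a)\in Z^*$ such that, with $u=z^{(k+1)}$, either
$u\notin Y_k$, or $z\in Z$ and one of the following holds:
$$u\in W_k,\qquad\frac1{q_k}\sum_im_k(T^{t_k(i)}u)>\eta_k,\qquad
a_k=0,\qquad T^{a_kH_k}u\notin G_k .$$
Each of these five events has measure at most $\eta_k$; for the one involving
$m_k$, use (A) and Markov's inequality. Hence $\nu(E_k)\le5\eta_k$, and
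$E=\bigcup_kE_k$ has measure at most $10^{-3}$.

\begin{definition}
A pair of points $z=(x,a)\in Z$, $z'=(x',a')\in Z^*$ is $(k,\psi)$-defective
if
\begin{itemize}
\item $z,z'\notin E_k$, and $z^{(k)}$ is $\psi$-close to $z'^{(k)}$ at level
$k$;
\item either $a_k\ne a_k'$, or $z^{(k+1)}$ is not close to $z'^{(k+1)}$ at
level $k+1$.
\end{itemize}
\end{definition}

So for a pair outside $E_k$ that is not defective, closeness passes to the
next level and the $k$th digits agree. The following estimate says that every
matching has few defective pairs.

\begin{lemma}\label{count}
Let $z\in Z$, $z'\in Z^*$, and let $M\subset[0,N)\times[0,N')$ be a matching.
For any $k$ and $\psi$, the number of $(n,n')\in M$ for which
$(V^nz,V^{n'}z')$ is $(k,\psi)$-defective is at most
$$6\eta_k(N+N'+4Q_{k+1}).$$
\end{lemma}

\begin{proof}
By monotonicity, $M$ joins at most $(N+N')/Q_{k+1}+4$ pairs of $(k+1)$-blocks.
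We show that each such pair of blocks contains at most $6\eta_kQ_{k+1}$
defective pairs from $M$.

Suppose that it contains at least one. Let $x,x'$ be the first coordinates of
the initial points of the two blocks. Then $x\notin W_k$, $x'\in Y_k$, and
$q_k^{-1}\sum_im_k(T^{t_k(i)}x)\le\eta_k$. Assign to a pair from $M$ the cell
$(a_k,a'_k)$ formed by the $k$th digits of its points. Each row and each
column of cells receives at most $Q_k$ pairs.

By \eqref{base}, a defective pair with different digits lies in a marked cell.
Among the cells containing such pairs, choose a maximal family with distinct
rows and distinct columns. This family is a matching, because $M$ is. By
Lemma~\ref{random}(a) it has at most $2\eta_kq_k$ elements. By maximality, its
rows and columns cover all the cells in question. This accounts for at most
$4\eta_kQ_{k+1}$ pairs.

If there is a defective pair with equal digits, then $D_t(x,x')<\eta_k$ by
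\eqref{next}. Apply \eqref{disc} to the indicator $f$ of $\psi$-closeness. The
integral of $f(\cdot,u')$ with respect to $\mu_u$ is at most $m_k(u)$. Hence
there are at most $2\eta_kq_k$ indices $i$ for which $T^{t_k(i)}x$ is
$\psi$-close to $T^{t_k(i)}x'$. This accounts for at most $2\eta_kQ_{k+1}$
further pairs.
\end{proof}

\subsection{Balls of the $\bar f$-metric}

Regard $\zeta$ as a partition of $Z$ through the first coordinate, and let
$\bar f_N$ be the corresponding semimetric for $V$. Call $z\in Z$
{\it $(K,N)$-regular} if the segment $z,Vz,\dots,V^{N-1}z$ lies in one
$K$-block and has at most $N/10$ points in $E$.

\begin{proposition}\label{balls}
Let $c>0$, let $K$ be sufficiently large in terms of $c$, and let $N\ge cQ_K$.
If $z,\tilde z\in Z$ are $(K,N)$-regular and $\bar f_N(z,\tilde z)<1/2$, then
$z^{(K)}\in B_K(\tilde z^{(K)})$.
\end{proposition}

\begin{proof}
There is a matching with more than $N/2$ pairs, all of them close at level
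$0$. At most $N/5$ of these pairs involve a point of $E$. For large $K$ we
have $Q_{K-1}\le\eta_{K-1}Q_K\le N$. By Lemma~\ref{count}, the number of pairs
that are $(k,\mathrm{id})$-defective for some $k<K$ is at most
$$36N\sum_k\eta_k+24\eta_{K-1}N/c<N/10 .$$
So some pair avoids $E$ and is not defective at any level $k<K$. By induction
it is close at level $K$. Finally, the function $z\mapsto z^{(K)}$ is constant
on each of the two segments.
\end{proof}

\begin{corollary}\label{entropy}
For $N=\lfloor Q_K/2\rfloor$, the $\frac14$-entropy of $\bar f_N$ tends to
infinity with $K$.
\end{corollary}

\begin{proof}
By Markov's inequality, the $(K,N)$-regular points form a set of measure at
least $0.49$. By Proposition~\ref{balls} and (A), a ball of radius $1/4$ meets
this set in measure at most $\eta_K^2$.
\end{proof}

By the $\bar f$-criterion of standardness \cite{F,KS,ORW}, this already shows
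that $T\times S$ is not standard. We now go further.

\subsection{Straightening a Kakutani equivalence}

Suppose that $T\times S$ and $T'\times S$ are Kakutani equivalent. Then there
are sets $A\subset Z$ and $A'\subset Z'$ of positive measure and an
isomorphism $\Phi:A\to A'$ of the induced automorphisms $V_A$ and $V_{A'}$.
The map $\Phi$ multiplies the measure by $\beta=\nu(A')/\nu(A)$.

The construction of $S$ did not depend on $\Phi$. It is the maps $\psi$ that
allow us to handle an arbitrary $\Phi$.

\begin{lemma}\label{code}
For every $\gamma>0$ there is a number $J$ with the following property. For
all large $K$ there are maps $\psi_1,\dots,\psi_J:\PP_K\to\PP_K$ such that,
for all $z\in A$ outside a set of measure $\gamma$, the point $z^{(K)}$ is
$\psi_j$-close to $(\Phi z)^{(K)}$ at level $K$ for some $j\le J$.
\end{lemma}

\begin{proof}
For $z'\in A'$, let $w(z')$ be the $\zeta$-name of $\Phi^{-1}z'$ from time $0$
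up to, but not including, the first return to $A$. For $z'\in Z'\setminus A'$,
let $w(z')$ be the empty word. By Kac's formula, $\int|w|\,d\nu=\beta$. If
$z\in A$, the concatenation $w(\Phi z)w(V\Phi z)\cdots w(V^{n-1}\Phi z)$ is an
initial segment of the $\zeta$-name of $z$.

Put $\delta=\beta/10$. By truncation and approximation, we can find $l$, $L$
and a function $w_*$ on $Z'$, with values in the words of length at most $L$,
such that $\int d(w,w_*)\,d\nu<\delta$ and $w_*(x',a)$ depends only on
$a\bmod Q_l$ and on the atom of $\xi_l$ containing $x'$. Write
$$w_*^n(z')=w_*(z')\,w_*(Vz')\cdots w_*(V^{n-1}z').$$

By the ergodic theorem and Egorov's theorem, there is a set $A_0\subset A$
with $\nu(A\setminus A_0)\le\gamma/2$ such that the following holds for all
$z\in A_0$, all $n\ge n_0$, and $N=\lfloor\beta n\rfloor$:
$$\sum_{i<n}d(w,w_*)(V^i\Phi z)\le\delta n,\qquad
\Bigl|\sum_{i<n}|w(V^i\Phi z)|-\beta n\Bigr|\le\delta n,$$
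and at most $N/10$ of the points $z,\dots,V^{N-1}z$ lie in $E$. In particular,
the $\zeta$-name of $z$ of length $N$ is within $d$-distance $2\delta n+1$ of
$w_*^n(\Phi z)$.

Choose $c>0$ with $c(\beta+\beta^{-1})\le\gamma/2$, and put
$n=\lfloor cQ_K\rfloor$, where $K\ge l$ is large. Let $A_1$ consist of the
points $z\in A_0$ for which the segment of length $N$ starting at $z$ and the
segment of length $n$ starting at $\Phi z$ each lie in one $K$-block. Then
$\nu(A\setminus A_1)\le\gamma$, and the points of $A_1$ are $(K,N)$-regular.

Split the positions $0,\dots,Q_K-1$ into $J=\lceil3L/(\delta c)\rceil$
intervals of diameter at most $\delta n/L$. Suppose that $z,\tilde z\in A_1$,
that $(\Phi z)^{(K)}$ and $(\Phi\tilde z)^{(K)}$ lie in the same atom $C'$ of
$\PP_K$, and that the positions of $\Phi z$ and $\Phi\tilde z$ in their
$K$-blocks lie in the same interval. The atom $C'$ determines the values of
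$w_*$ along the whole $K$-block, because $\tau(b)<h_K$ for $b<Q_K$. Hence
$$d\bigl(w_*^n(\Phi z),w_*^n(\Phi\tilde z)\bigr)\le2\delta n .$$
The $\zeta$-names of $z$ and $\tilde z$ of length $N$ are therefore at
distance at most $6\delta n+2<N$. This means that $\bar f_N(z,\tilde z)<1/2$.
Since $N\ge c\beta Q_K/2$, Proposition~\ref{balls} gives
$z^{(K)}\in B_K(\tilde z^{(K)})$.

For each atom $C'$ and each $j\le J$, choose a point $\tilde z\in A_1$ that
corresponds to $C'$ and to the $j$th interval, and let $\psi_j(C')$ be the
atom containing $\tilde z^{(K)}$. If there is no such point, define
$\psi_j(C')$ arbitrarily. These maps have the required property on $A_1$.
\end{proof}

\begin{proposition}\label{straight}
There is a measure-preserving isomorphism $\Psi:Z\to Z'$ that commutes with
$V$ and preserves the second coordinate.
\end{proposition}

\begin{proof}
For a typical $z\in A$, consider the pairs $(n,n')$ such that $0\le n<N$,
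$V^nz\in A$ and $\Phi V^nz=V^{n'}\Phi z$. They form a matching, and by the
ergodic theorem it lies in $[0,N)\times[0,N')$ with $N'=N/\beta+o(N)$. Apply
Lemma~\ref{count}, divide by $N$, and let $N\to\infty$. For all $k$ and $\psi$
we obtain
$$\nu\{z\in A:(z,\Phi z)\text{ is $(k,\psi)$-defective}\}
\le6(1+\beta^{-1})\eta_k .$$

Fix $\gamma$, and take $J$ and $\psi_j$ from Lemma~\ref{code}.Remove from $A$ the following points $z$:
\begin{itemize}
\item those in the exceptional set of that lemma;
\item those for which $z$ or $\Phi z$ lies in some $E_k$ with $k\ge K$;
\item those for which $(z,\Phi z)$ is $(K,\psi_j)$-defective for some $j$, or
$(k,\mathrm{id})$-defective for some $k>K$.
\end{itemize}
The removed set has measure at most
$\gamma+(1+\beta^{-1})(6J+16)\eta_K$. For every remaining $z$, induction on
$k$ shows that the second coordinates of $z$ and $\Phi z$ have the same digits
at all places $k\ge K$. As $J$ does not depend on $K$, we may let $K\to\infty$
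and then $\gamma\to0$. It follows that for almost every $z\in A$ these
coordinates differ by an integer.

The map $\Phi$ sets up a bijection between the $V$-orbits in $Z$ and those in
$Z'$. We have just shown that corresponding orbits project, bijectively, onto
the same coset of $\mathbb Z$ in $\OO$. Let $\Psi$ identify the points of
corresponding orbits that have the same projection. It is a bijection
commuting with $V$. On countably many pieces it has the form $V^i\Phi V^j$, so
it multiplies the measure by $\beta$. Both spaces have measure one, and hence
$\beta=1$.
\end{proof}

\section{Criterion for isomorphism and distality in terms of products}

We can now prove the main results.

\begin{theorem}\label{rigid}
Let $T$ and $T'$ be ergodic automorphisms of zero entropy, and suppose that
$T$ is not distal. There is a weakly mixing automorphism $S$ of rank one such
that $T\times S$ and $T'\times S$ are Kakutani equivalent only if $T$ and $T'$
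are isomorphic.
\end{theorem}

\begin{proof}
Take $S$ from Section~4 and suppose that the products are equivalent. The map
of Proposition~\ref{straight} has the form $\Psi(x,a)=(\Psi_ax,a)$, where
$\Psi_a:X\to X'$ is an isomorphism of measure spaces for almost every $a$. Let
$\Lambda_a$ be the measure on $X\times X'$ carried by the graph of $\Psi_a$,
and put $U=T\times T'$. Since $\Psi$ commutes with $V$, we have
$\Lambda_{a+1}=U^{r(a)}\Lambda_a$. We show that $\Lambda_a$ is $U$-invariant.

Let $f$ be the indicator of $C\times C'$, where $C\subset X$ and
$C'\subset X'$ are atoms of some $\xi_l$, and put
$$\Delta(a)=\int(f\circ U-f)\,d\Lambda_a .$$
Let $\Delta_k$ be the average of $\Delta$ over the $k$th digit of $a$, the
other digits being fixed. Then $\Delta_k\to\Delta$ in $L^1$, because this
averaging is a contraction and fixes the functions of the preceding digits.

For $k\ge l$, write $a=a^0+iQ_k+b$ with $a^0\equiv0\bmod Q_{k+1}$,
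$0\le i<q_k$ and $0\le b<Q_k$. Then
$\Lambda_a=U^{\tau(b)+t_k(i)}\Lambda_{a^0}$. With $f_b=f\circ U^{\tau(b)}$ we
get
$$\Delta_k(a)=\int\frac1{q_k}\sum_i
\bigl(f_b\circ U^{t_k(i)+1}-f_b\circ U^{t_k(i)}\bigr)\,d\Lambda_{a^0}.$$
The function $f_b$ is the indicator of a rectangle whose sides are unions of
atoms of $\PP_k$. Also $\Lambda_{a^0}(Y_k\times Y_k)\ge1-\eta_k$.
Lemma~\ref{random}(b) therefore gives $|\Delta_k|\le R_k^{-1}+3\eta_k$, and so
$\Delta=0$ almost everywhere.

There are countably many functions $f$, and they determine a measure. Hence
$\Lambda_a$ is $U$-invariant for almost every $a$. This means that
$\Psi_aT=T'\Psi_a$.
\end{proof}

\begin{theorem}\label{class}
For ergodic automorphisms $T$ and $T'$ of zero entropy, the products
$T\times S$ and $T'\times S$ are Kakutani equivalent for every weakly mixing
$S$ of rank one if and only if $T$ and $T'$ are isomorphic or both are distal.
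\end{theorem}

\begin{proof}
Every such $S$ is standard \cite{ORW}, and its products with $T$ and $T'$ are
ergodic. If $T$ and $T'$ are distal, both products are standard by
Proposition~\ref{distal}, hence equivalent. The case of isomorphic $T$ and
$T'$ is trivial. If one of the two automorphisms is not distal, the converse
is Theorem~\ref{rigid}.
\end{proof}

The solution of the multiplier problem is the special case in which $T'$ is
trivial.

\begin{theorem}\label{mult}
For an ergodic automorphism $T$, the following conditions are equivalent.

{\rm1.} $T$ is distal.

{\rm2.} Every ergodic joining of $T$ with a standard automorphism is standard.

{\rm3.} $T\times S$ is standard for every weakly mixing $S$ of rank one.
\end{theorem}

\begin{proof}
Condition 1 implies Condition 2 by Proposition~\ref{distal}, and Condition 2
implies Condition 3. Under Condition 3, the automorphism $T$ has zero entropy,
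and $T\times S$ is Kakutani equivalent to $S$ for all such $S$. Apply
Theorem~\ref{class} with $T'$ the identity of a one-point space. This $T'$ is
distal, so either alternative shows that $T$ is distal.
\end{proof}

\section{Comparison with earlier examples and concluding remarks}

\subsection{Nonstandard products}

By Theorem~\ref{mult}, every nontrivial weakly mixing automorphism has a
nonstandard product with some weakly mixing automorphism of rank one. This
includes the automorphisms of \cite{G,GK}, whose squares are standard.
Kanigowski and de la Rue \cite{KR} proved such a statement for weakly mixing
rank one automorphisms with increasing spacers and polynomially many cuts.
Their second factor is an explicit staircase. Ours is chosen at random, but
the only condition on the first factor is the necessary one.

The bookkeeping in Section~5, where each matched pair is charged to the level
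at which closeness is lost, resembles the decomposition by scales in
\cite{KR}. The $\varepsilon$-entropy of $\bar f_N$ in Corollary~\ref{entropy}
is the quantity behind Ratner's invariants \cite{R2}. The new ingredient is
the use of average metrics in place of explicit estimates for the divergence
of orbits. Non-distality enters only at level zero. After that,
Proposition~\ref{thin} makes the balls as small as we like at each new level,
however slowly the entropy of the average metrics grows. The losses at the
different levels can therefore be made summable.

\subsection{Positive entropy}

The entropy assumption in Theorem~\ref{class} cannot be dropped. The product
of a Bernoulli shift with a weakly mixing standard automorphism is loosely
Bernoulli, and all loosely Bernoulli automorphisms of finite positive entropy
are Kakutani equivalent \cite{F,ORW}. In our proof, zero entropy bounds the
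number of atoms in $Y_k$, which is needed in Lemma~\ref{random}.

Factors of loosely Bernoulli automorphisms are loosely Bernoulli \cite{ORW}.
So Theorem~\ref{mult} also shows that if $T\times S$ is loosely Bernoulli for
every weakly mixing $S$ of rank one, then the Pinsker factor of $T$ is distal.
Our method gives no further information in positive entropy.

\medskip\noindent\textbf{Question.}
Let $T$ be a $K$-automorphism whose product with every standard automorphism
is loosely Bernoulli. Must $T$ be a Bernoulli shift?

\end{document}
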